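\documentclass[11pt]{article}

\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{parskip}
\usepackage{sectsty}
\usepackage{hyperref}
\allsectionsfont{\centering}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{theoA}{Theorem}
\newtheorem{corA}[theoA]{Corollary}
\renewcommand{\thetheoA}{\Alph{theoA}}

\newcommand{\irr}{\operatorname{Irr}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\out}{\operatorname{Out}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
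\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sR}{{}^*\!R}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\title{\bf The Character Triple Conjecture for maximal defect characters at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that Sp\"ath's Character Triple Conjecture is true for the characters of maximal defect in any block of a finite group, whatever the prime. Rossi had obtained this for the prime $2$. The full conjecture follows for all blocks with abelian defect groups. The main step is a proof of the inductive Alperin--McKay condition, and so of the Alperin--McKay Conjecture, at odd primes. Its new input is the numerical blockwise Alperin Weight Conjecture, proved in a recent preprint of OpenAI, which we apply at an auxiliary prime to groups of Lie type over a larger field.
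\end{abstract}

\section*{Introduction}

The counting conjectures of block theory express numbers of characters of a finite group in terms of its $p$-local subgroups. Dade's conjectures do this one defect at a time. Sp\"ath's Character Triple Conjecture \cite{Spa17} strengthens them by asking for bijections that respect automorphisms, Clifford theory and blocks. It has been proved for $p$-solvable groups \cite{Ros22} and reduced to quasi-simple groups \cite{Ros24}. For arbitrary groups, Rossi \cite[Theorem A]{Ros-max} proved it for characters of maximal defect when $p=2$; at odd primes he obtained a version without blocks, for characters of $p'$-degree. The purpose of this paper is to remove the restriction on the prime.

\begin{theoA}\label{thm:A}
Let $p$ be any prime and $B$ a $p$-block of a finite group. Then $B$ satisfies the Character Triple Conjecture for the defect $d(B)$.
\end{theoA}

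When the defect groups are abelian no other defect occurs, and we get the following extension of \cite[Corollary B]{Ros-max}.

\begin{corA}\label{cor:B}
At every prime, all blocks with abelian defect groups satisfy the Character Triple Conjecture.
\end{corA}

Rossi showed that Theorem \ref{thm:A} is equivalent to the inductive Alperin--McKay condition, recalled as Conjecture \ref{conj:iAM} below. Our work consists in proving that condition.

\begin{theoA}\label{thm:C}
The inductive Alperin--McKay condition holds for all finite groups and all primes. In particular, every block has as many characters of height zero as its Brauer correspondent.
\end{theoA}

For $p=2$ this is due to Ruhstorfer \cite{Ruh25}. For odd $p$, the reductions in \cite{Spa13}, \cite{NS14} and \cite{Ruh22a} leave essentially the quasi-isolated blocks of groups of Lie type in non-defining characteristic. For $p\geq5$, type $A$ was settled in \cite{Ruh22b}, following \cite{BS20}, and types $B$ and $C$ in \cite{BR23}. The analogous condition without blocks, for the McKay Conjecture, was completed by Cabanes and Sp\"ath \cite{CS26}. In all this work the hard part is local: one needs to know how characters of an $e$-split Levi subgroup extend to its normaliser, and how automorphisms act on the extensions. This has been done by computing in each type.

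We obtain this information by counting. The blockwise Alperin Weight Conjecture, in its numerical form, is the main theorem of the preprint \cite{OAI26}. Our results for odd $p$ depend on that theorem, which we use only for blocks with abelian defect groups. Through the Glauberman correspondence, an $e$-Harish-Chandra series of a group over $\mathbb{F}_q$ becomes the set of fixed characters in an $\ell$-block with abelian defect groups of the same group over $\mathbb{F}_{q^r}$, where $r$ and $\ell$ are large primes. The weight conjecture then equates a global and a local sum of roots of unity. Since one of the two sums is as large as it can be, the equality determines the other term by term. Properties of complex reflection groups turn this into an isomorphism of character triples.

The global ingredients are not ours. They are the generalised Harish-Chandra theory of \cite{BMM93} in the equivariant form of \cite{CS13} and \cite{Ros-HC}, the theorem on stabilisers completed in \cite{Spa25}, and the classification of blocks in \cite{KM13} and \cite{KM15}. Bijections like those of Theorem \ref{thm:series} were proposed in \cite{Ros-HC}, following \cite{Mal07} and \cite{Mal14}, and were constructed there under local hypotheses. The compatibility of Lusztig induction with the Glauberman correspondence is due to Cotner \cite{Cot26}, building on Digne \cite{Dig99}.

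Section \ref{sec:prelim} states the conjectures and the results we quote. Section \ref{sec:count} contains the counting identity and two lemmas on cohomology, which are applied to $e$-Harish-Chandra series in Section \ref{sec:series}. Section \ref{sec:qi} treats quasi-isolated blocks. Theorem \ref{thm:C} is proved in Section \ref{sec:C}, and Theorem \ref{thm:A} and Corollary \ref{cor:B} in Section \ref{sec:AB}.

\section{Preliminaries and notation}\label{sec:prelim}

We use the notation of \cite{Ros-max}. Thus $\bl(\chi)$ is the block of $\chi$, the set $\irr_0(B)$ consists of the characters of height zero in $B$, and stabilisers are written as subscripts. We write $1_B$ for the idempotent of $B$, and fix a maximal ideal $\fp$ over $p$ in the ring of algebraic integers, with residue field $k$.

Let $Z$ be a normal $p$-subgroup of $G$. Then $\cC^d(B,Z)_\pm$ is the set of pairs $(\sigma,\vartheta)$, where $\sigma$ is a chain $Z=D_0<\dots<D_n$ of $p$-subgroups normal in $D_n$ with $(-1)^n=\pm1$, and $\vartheta\in\irr(G_\sigma)$ has defect $d$ and satisfies $\bl(\vartheta)^G=B$. The symbol $\sim_G$ denotes $G$-block isomorphism of character triples \cite[Definition 3.6]{Spa17}.

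\begin{conj}[Character Triple Conjecture]\label{conj:CTC}
Let $G\unlhd A$ with $Z=O_p(G)$ central in $G$, let $B$ be a block of $G$ with non-central defect groups, and let $d\geq0$. There is an $A_B$-equivariant bijection $\cC^d(B,Z)_+/G\to\cC^d(B,Z)_-/G$ such that
$(A_{\sigma,\vartheta},G_\sigma,\vartheta)\sim_G(A_{\rho,\chi},G_\rho,\chi)$
whenever the orbits of $(\sigma,\vartheta)$ and $(\rho,\chi)$ correspond.
\end{conj}

\begin{conj}[inductive Alperin--McKay condition]\label{conj:iAM}
Let $G\unlhd A$, and let $B$ be a block of $G$ with defect group $D$ and Brauer correspondent $B'$. There is an $N_A(D)_B$-equivariant bijection $\chi\mapsto\chi'$ from $\irr_0(B)$ to $\irr_0(B')$ such that
$(A_\chi,G,\chi)\sim_G(N_A(D)_\chi,N_G(D),\chi')$.
\end{conj}

A non-abelian simple group is \emph{AM-good} if all its covering groups satisfy Conjecture \ref{conj:iAM}. By \cite[Theorem 7.1]{NS14}, the conjecture holds for $G$ when every non-abelian simple group involved in $G$ is AM-good. For a given $G$ it is enough to consider one group $A$ that induces all automorphisms of $G$ \cite[Theorem 5.3]{Spa17}.

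\subsection*{Central and block isomorphisms}

Let $(A,G,\chi)$ and $(H,N,\psi)$ be character triples with $A=GH$, $N=G\cap H$ and $C_A(G)\leq H$. A \emph{central isomorphism} is a pair $(\cP,\cP')$ of associated projective representations with the same factor set $\alpha$, whose values are roots of unity, and the same scalars on $C_A(G)$. It induces bijections $\irr(A'\mid\chi)\to\irr(A'\cap H\mid\psi)$ for $G\leq A'\leq A$.

Let $z$ be the sum of a $G$-conjugacy class of $A$. Then $z$ acts as a scalar in $\cP$, and the part of $z$ supported on $H$ acts as a scalar in $\cP'$. Denote these scalars modulo $\fp$ by $\omega_\cP(z)$ and $\omega_{\cP'}(z)$. If $H$ contains the centraliser in $A$ of a defect group of $\bl(\psi)$, then the pair is a $G$-block isomorphism exactly when $\omega_\cP=\omega_{\cP'}$. The same test applies to triples in two such subgroups $H$; see \cite[Section 4]{NS14} and \cite[Section 3]{Spa17}. The next lemma is a form of a known argument with Dade's ramification group; compare \cite[Section 1]{Ruh22a}.

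\begin{lem}\label{lem:mu}
Let $(\cP,\cP')$ be a central isomorphism. Suppose that $H=N_A(Q)$ for a $p$-subgroup $Q$ of $G$, and that $\bl(\psi)^G=\bl(\chi)=B$. There are a normal subgroup $J$ of $A$ with $GC_A(G)\leq J\leq GC_A(Q)$, and an $A$-invariant linear character $\mu$ of $J/GC_A(G)$ of $p'$-order, with the following properties.
\begin{enumerate}
\item $J$ fixes every character in $\irr(B)$.
\item Let $G\leq A'\leq A$ and let $\nu$ be a linear character of $A'/G$ of $p'$-order. Then $(\nu\cP,\cP')$ is a block isomorphism on $A'$ if and only if $\nu=\mu$ on $A'\cap J$.
\item Let $GC_A(G)\leq A_0\unlhd A$, where $A/A_0$ embeds in the product of $\fS_3$ and a cyclic group. If $\mu$ is trivial on $A_0\cap J$, then $(A,G,\chi)\sim_G(H,N,\psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x\in A/G$ let $\mathcal{Z}_x$ be the $k$-span of the $G$-class sums in $x$. Both $\omega=\omega_\cP$ and $\omega'=\omega_{\cP'}$ satisfy $\omega(z)\omega(z')=\alpha(x,x')\omega(zz')$ for $z\in\mathcal{Z}_x$ and $z'\in\mathcal{Z}_{x'}$. For $\omega'$ this holds because it factors through $\br_Q$. The two maps agree on $\mathcal{Z}_1$, so $\omega(z)^n=\omega'(z)^n$ for $n=|A:G|$. Hence they have the same kernel on each $\mathcal{Z}_x$, the cosets on which they are non-zero form a group $J/G$, and on these cosets $\omega'=\mu(x)\omega$ for a homomorphism $\mu$. Lift $\mu$ to a character of $p'$-order. Conjugation by an element of $H$ changes $\omega$ and $\omega'$ by the same factor, which depends only on $\alpha$. So $J$ is normal, $\mu$ is invariant, and (ii) holds.

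If $\omega(z)\neq0$ for a class sum $z\in\mathcal{Z}_x$, then $z^n$ acts invertibly on each irreducible representation in $B$, which is therefore $x$-stable. This gives (i). In (iii), the derived subgroup of $A/A_0$ is trivial or is non-central of order $3$. By invariance $\mu$ is trivial on its intersection with $JA_0/A_0$. So $\mu$ extends to $A/A_0$, and (ii) applies.
\end{proof}

\subsection*{Groups of Lie type}

Let $\bG$ be a simple, simply connected algebraic group with a Frobenius endomorphism $F$ over $\mathbb{F}_q$, such that $G=\bG^F$ is quasi-simple. Algebraic groups are set in bold, and the same letter in italics denotes the $F$-fixed points. Let $\bG\leq\wt\bG$ be a regular embedding to which the field and graph automorphisms extend. We take $\wt\bG=\GL_n$ in type $A$, and $\wt\bG=\bG$ in the other types when $Z(\bG)=1$. Let $E$ be the group of field and graph automorphisms of $\wt G$, and put $A=\wt G\rtimes E$. Then $A$ induces $\aut(G)$, we have $C_A(G)=Z(\wt G)$, and $E$ embeds in the product of $\fS_3$ and a cyclic group. We write $R$ and $\sR$ for Lusztig induction and restriction, and use the following facts.

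\begin{enumerate}[label=(L\arabic*)]
\item Restriction along a regular embedding is multiplicity free (Lusztig), and $R$ commutes with this restriction and with the corresponding induction; see \cite{GM20}.
\item The Mackey formula holds for $R$ and $\sR$. This is \cite{BM11}, except for three groups over $\mathbb{F}_2$, which are covered by \cite{Cot26}.
\item Every $\wt G$-orbit on $\irr(G)$ contains a character $\chi$ with $A_\chi=\wt G_\chi E_\chi$. This theorem of Cabanes and Sp\"ath was completed in \cite{Spa25}.
\end{enumerate}

Fix $e\geq1$. For an $e$-split Levi subgroup $\bL$ of $\bG$, let $\bS$ be the Sylow $\Phi_e$-torus of $Z^\circ(\bL)$, and put $\wt\bL=\bL Z(\wt\bG)$, $N=N_G(\bL)$ and $\wt N=N_{\wt G}(\bL)$. Let $\wt\lambda$ lie in the Lusztig series $\cE(\wt L,u)$, and let $\lambda_u$ be its Jordan correspondent, a unipotent character of the fixed points of $\bL_u=C_{\wt\bL^*}(u)$. We call $\wt\lambda$ \emph{cuspidal} if it is $e$-Jordan-cuspidal \cite{KM15}. This means that $\lambda_u$ is $e$-cuspidal and that the centres of $\bL_u$ and $\wt\bL^*$ have the same Sylow $\Phi_e$-torus. The constituents $\lambda$ of $\wt\lambda_L$ are then also called cuspidal. We write $\cE(\wt G,\wt\lambda)$ and $\cE(G,\lambda)$ for the sets of constituents of $R\wt\lambda$ and $R\lambda$.

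The next proposition collects known results; outside type $E$ compare \cite[Theorem A]{Ros-HC}. We leave aside the following case, which is handled separately in Section \ref{sec:qi}:
\begin{equation}\tag{$*$}
\bG\text{ has type }E_8,\qquad e>2,\qquad C_{\bG^*}(u)\text{ has type }E_7A_1\text{ or }E_6A_2.
\end{equation}

\begin{prop}\label{prop:param}
Let $\wt\lambda$ be cuspidal and not as in $(*)$, and put $W=\wt N_{\wt\lambda}/\wt L$.
\begin{enumerate}
\item $A_\bL/\wt L$ has a complex representation on which $W$ acts faithfully as a reflection group.
\item There is a bijection $\eta\mapsto\wt\chi_\eta$ from $\irr(W)$ to $\cE(\wt G,\wt\lambda)$ with $\langle R\wt\lambda,\wt\chi_\eta\rangle=\pm\eta(1)$. If $a\in A_\bL$ and $\nu\in\irr(\wt G/G)$ satisfy $\wt\lambda^a=\nu\wt\lambda$, then $\wt\chi_\eta^{\,a}=\nu\wt\chi_{\eta^a}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\bC=C_{\wt\bG^*}(u)$. The Digne--Michel Jordan decomposition is compatible with automorphisms and with multiplication by $\irr(\wt G/G)$, and it identifies $W$ with the relative Weyl group of $(\bL_u,\lambda_u)$ in $\bC$ \cite[Theorem 3.1, Corollary 3.3]{CS13}. A pair $(a,\nu)$ as in (ii) corresponds to a bijective endomorphism of $\bC$ fixing $(\bL_u,\lambda_u)$. For unipotent characters, (ii) is \cite[Theorem 3.2]{BMM93} together with \cite[Theorem 3.4]{CS13}.

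By (L2) and \cite[Theorems 4.7.2 and 4.7.5]{GM20}, a Jordan decomposition commutes with $R$, except possibly for the two centralisers in $(*)$. For these and $e\leq2$, the character $R\wt\lambda$ is computed in \cite[Section 6]{KM13} and has the multiplicities in (ii); that computation does not use the congruence imposed there on $q$. The choice of Jordan decomposition does not affect equivariance. It is unique when all factors of $\bC$ are classical. If a proper centraliser $\bC$ has an exceptional factor, then its factors are pairwise non-isomorphic and of types $A$ and $E$, so $(a,\nu)$ fixes every character on both sides. This proves (ii).

The relative Weyl group is a reflection group on an eigenspace $V$ of $F$ in $Y(\bS)\otimes\CC$, where $Y(\bS)$ is the cocharacter lattice; see \cite[Section 3 and Table 1]{BMM93}. Elements of $A_\bL$ act on $V$ up to powers of $F$, and $F$ is a scalar on $V$. After twisting by a character of the infinite cyclic group of field endomorphisms, $F$ acts trivially. This proves (i).
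\end{proof}

\section{Counting invariant characters}\label{sec:count}

Let $K\unlhd X$ be finite groups, and let $x,y\in X$ satisfy $[x,y]\in K$. If $\chi\in\irr(K)$ is fixed by $x$ and $y$, put
\[c_\chi(x,y)=\alpha(x,y)/\alpha(y,x),\]
where $\alpha$ is the factor set of a projective representation of $X_\chi$ associated with $\chi$. This root of unity depends only on $\chi$, $xK$ and $yK$. Otherwise put $c_\chi(x,y)=0$. For a set or a block $\cX$ of characters put $c_\cX=\sum_{\chi\in\cX}c_\chi$. In particular, $c_\cX(x,1)$ is the number of characters in $\cX$ fixed by $x$.

The weight conjecture \cite{OAI26} says that in any block the number of irreducible Brauer characters equals the number of conjugacy classes of weights. It implies that a block with abelian defect groups has as many ordinary characters as its Brauer correspondent \cite[Section 5]{KR89}. We use it only in the next proof.

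\begin{prop}\label{prop:trace}
Let $\ell$ be a prime not dividing $|X:K|$. Let $\beta$ be an $X$-stable $\ell$-block of $K$ with abelian defect group $P$ and Brauer correspondent $\beta'$. Then $c_\beta(x,y)=c_{\beta'}(x,y)$ for all $x,y\in N_X(P)$ with $[x,y]\in K$.
\end{prop}

\begin{proof}
We may assume that $U=X/K$ is generated by $xK$ and $yK$, and we argue by induction on $|U|$. Put $\delta=c_\beta-c_{\beta'}$, a function on $U\times U$.

A character $\gamma$ of $U\wedge U$ is the commutator form of a central extension of $U$ by a cyclic $\ell'$-group with a faithful character $\iota$. Pull this extension back to $X$. The number of its irreducible characters over $\chi\times\iota$ is the order of the radical of the form $\gamma c_\chi$ on $U_\chi$. Hence the number over $\beta\times\iota$ is $|U|^{-1}\sum_{u,v\in U}\gamma(u\wedge v)c_\beta(u,v)$, and the same formula holds for $\beta'$. The blocks over $\beta\times\iota$ have defect group $P$, and by the Harris--Kn\"orr theorem their Brauer correspondents are the blocks over $\beta'\times\iota$. Therefore
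\[\sum_{u,v\in U}\gamma(u\wedge v)\,\delta(u,v)=0\qquad\text{for all }\gamma .\]
By Fourier inversion, $\delta$ sums to zero on each fibre of $(u,v)\mapsto u\wedge v$. By induction, $\delta(u,v)=0$ unless $u$ and $v$ generate $U$. For generating pairs only $U$-invariant characters contribute, so $\delta(u,v)$ depends only on $u\wedge v$. Thus $\delta=0$.
\end{proof}

\begin{lem}\label{lem:glauberman}
Let $K^\sharp\unlhd X^\sharp$ be stable under an automorphism $\tau$ of prime order $r\nmid|X^\sharp|$, with fixed points $K\unlhd X$. Let $\chi\in\irr(K)$ be the Glauberman correspondent of $\chi^\sharp\in\irr(K^\sharp)$. Then $c_{\chi^\sharp}(x\tau,y)=c_\chi(x,y)$ for all $x,y\in X$ with $[x,y]\in K$.
\end{lem}

\begin{proof}
We may assume that $x$ and $y$ fix $\chi$. By coprimality, the operator of $\tau$ in the canonical extension of $\chi^\sharp$ commutes with those of $x$ and $y$. So $c_{\chi^\sharp}(x\tau,y)=c_{\chi^\sharp}(x,y)$, and $x$ and $y$ preserve the eigenspaces of $\tau$. By \cite[Theorem 13.6]{Isa76}, the multiplicities $m_0,m_1$ of $\chi$ in the fixed space and in one other eigenspace differ by $1$. On the two multiplicity spaces, $x$ and $y$ induce operators whose commutator is the scalar $c=c_{\chi^\sharp}(x,y)/c_\chi(x,y)$. Taking determinants gives $c^{m_0}=c^{m_1}=1$, so $c=1$.
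\end{proof}

Call a class $[\alpha]\in H^2(H,\CC^\times)$ \emph{symmetric} if $\alpha(x,y)=\alpha(y,x)$ whenever $x$ and $y$ commute. These classes form the Bogomolov multiplier of $H$.

\begin{lem}\label{lem:reflection}
Let $W\leq\GL(V)$ be a finite complex reflection group.
\begin{enumerate}
\item Every symmetric class of $W$ is trivial.
\item Every $\eta\in\irr(W)$ extends to its stabiliser in $N_{\GL(V)}(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
The symmetric classes form the unramified Brauer group of $\CC(V)^W$ \cite{Bog88}. This field is purely transcendental, which gives (i).

The normaliser in (ii) is the product of $\GL(V^W)$ and of wreath products of normalisers of irreducible factors. By tensor induction we may assume that $W$ is irreducible. The character $\eta$ extends invariantly to $W\CC^\times$, so the obstruction lies in the Schur multiplier of its stabiliser in $N_{\GL(V)}(W)/W\CC^\times$. This quotient is cyclic or $\fS_3$, except that it is $\mathfrak{A}_4$ for $W=G(3,3,3)$ \cite[Section 3]{MM10}. So only this last group remains. Its characters of degrees $1$ and $3$ are $1$, $\det$, $V$, $V^*$, $V\otimes\det$ and $V^*\otimes\det$, which extend. The other four have degree $2$ and stabiliser $C_3$ in $\mathfrak{A}_4$.
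\end{proof}

\begin{lem}\label{lem:bogomolov}
Let $G$, $\wt G$ and $E$ be as in Section \ref{sec:prelim}. Let $GZ(\wt G)\leq G_1\leq\wt G$ be normalised by $E_1\leq E$, and put $\Lambda=\irr(G_1/G)$. Let $H\leq\Lambda\rtimes E_1$, and suppose that the characters in $H\cap\Lambda$ are trivial on $Z(\wt G)$. Then every symmetric class of $H$ is trivial.
\end{lem}

\begin{proof}
We may assume that $H$ has prime power order. Consider the central extension defined by a symmetric class. It splits if it has an $H$-invariant splitting over some $H_1\unlhd H$ with cyclic quotient. Such a splitting exists in two cases.

First let $H_1$ be abelian, so that the extension splits over it. A generator $x$ of $H/H_1$ changes a splitting by a character of $H_1$ that is trivial on $C_{H_1}(x)$. This character has the form $\kappa^x\kappa^{-1}$, and we correct the splitting by $\kappa$. Next let $H_1$ be non-abelian dihedral. The extension splits over $H_1$ by the first case. Its splittings correspond to the $H_1$-invariant choices of involutions lifting the non-central involutions of $H_1$. Choose such a lift for one element of each $H$-class and conjugate it. This is well defined by symmetry, and gives an invariant splitting.

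Now put $Z=H\cap\Lambda$. If $E$ is cyclic, take $H_1=Z$. Otherwise let $H_1$ consist of the elements whose image in $E$ is a graph automorphism. If $H_1$ is not abelian, then $H$ is a $2$-group and the type is $A$ or $D$. In type $A$ the graph automorphism inverts the cyclic group $\Lambda$, so $H_1$ is dihedral. In type $D$ we have $|Z|=4$ and $C_{H_1}(Z)=Z$. Then $C_H(Z)/Z$ is cyclic, so $C_H(Z)$ is abelian of index $2$, and we use it in place of $H_1$.
\end{proof}

\section{Generalised Harish-Chandra series and character triples}\label{sec:series}

The prime $p$ plays no role in this section. We prove the following.

\begin{theo}\label{thm:series}
Let $\wt\lambda\in\irr(\wt L)$ be cuspidal and not as in $(*)$, and let $\lambda\in\irr(L)$ lie under it. There is an $A_{\bL,\lambda}$-equivariant bijection $\cE(G,\lambda)\to\irr(N\mid\lambda)$, $\chi\mapsto\psi$, with the following properties.
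\begin{enumerate}
\item $\langle R\lambda,\chi\rangle=\pm\langle\lambda,\psi_L\rangle$.
\item There is a central isomorphism between $(A_\chi,G,\chi)$ and $(A_{\bL,\psi},N,\psi)$. The resulting bijection $\irr(\wt G\mid\chi)\to\irr(\wt N\mid\psi)$ sends characters in $\cE(\wt G,\wt\lambda)$ to characters over $\wt\lambda$.
\end{enumerate}
\end{theo}

On any $F$-stable maximal torus of $\wt\bG$, the map $F$ acts as $q$ times an automorphism of finite order. Let $r$ be a large prime that is congruent to $1$ modulo $e$ and modulo all these orders. For an $F$-stable subgroup $\bH\leq\wt\bG$, let $\tau$ be the cyclic shift of $\bH^r$ and put
\[H^\sharp=(\bH^r)^{\tau F}\cong\bH^{F^r}.\]
The fixed points of $\tau$ on $H^\sharp$ form $H$. Since $|\wt G^\sharp|\equiv|\wt G|\pmod r$, the action is coprime. Write $\chi\mapsto\chi^\sharp$ for the inverse of the Glauberman correspondence. It respects lying over \cite[Theorem 13.29]{Isa76}. The following is a variant of a result of \cite{Cot26}; we include a proof in the form we need.

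\begin{lem}\label{lem:lift}
Let $\bM\leq\bH$ be $F$-stable Levi subgroups of $\bG$ or of $\wt\bG$. If $r$ is large enough, then for all $\chi\in\irr(H)$
\[\sR(\chi^\sharp)=\sum_{\kappa\in\irr(M)}\pm\langle\sR\chi,\kappa\rangle\,\kappa^\sharp .\]
\end{lem}

\begin{proof}
Let $\bU$ be the unipotent radical of a parabolic subgroup of $\bH$ with Levi complement $\bM$. Then $R$ is defined by the variety $\bX=\{h\in\bH\mid h^{-1}F(h)\in\bU\}$. Define $\bX^\sharp$ in the same way from $\bH^r$, $\tau F$ and $\bU^r$. Its $\tau$-fixed points form $\bX$. By \cite[Theorem 3.2]{DL76}, the Lefschetz number of $g\in H\times M$ on $\bX$ equals that of $g\tau$ on $\bX^\sharp$, which is congruent modulo $r$ to that of $g$ on $\bX^\sharp$. On restriction to $H\times M$, a non-trivial $\tau$-orbit of characters sums to a multiple of $r$, and a fixed character becomes $\pm$ its correspondent modulo $r$. Hence
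\[\langle\sR\chi^\sharp,\kappa^\sharp\rangle\equiv\pm\langle\sR\chi,\kappa\rangle\pmod r.\]
The number of terms in the Mackey formula for $\sR\circ R$ is at most the order of the Weyl group of $\bG$. By induction on the rank, the operator norm of $\sR$ on $H^\sharp$ is therefore bounded independently of $r$. For large $r$ the congruences are thus equalities, and $\sR\chi^\sharp$ cannot contain an orbit of $r$ constituents.
\end{proof}

By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $er$. Then $\ell>r$, so $\ell$ divides neither $|A|$ nor the order of the Weyl group, and $q^r$ has order $e$ modulo $\ell$. Put $P=Z(L^\sharp)_\ell$. The centraliser of $P$ is $\bL^r$ \cite[Proposition 13.19]{CE04}, so $N_{G^\sharp}(P)=N^\sharp$. Since $\tau$ has no non-trivial fixed point on $P$, every $\tau$-fixed irreducible character of $L^\sharp$ or $N^\sharp$ is trivial on $P$.

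\begin{lem}\label{lem:blocks}
Let $\lambda\in\irr(L)$ be cuspidal. Then the $\ell$-block $\beta=\bl(\lambda^\sharp)^{G^\sharp}$ has defect group $P$. The $\tau$-fixed characters of $\beta$ and of its Brauer correspondent are the lifts of $\cE(G,\lambda)$ and of $\irr(N\mid\lambda)$, respectively. The sets $\cE(G,\lambda)$ of non-conjugate cuspidal pairs $(\bL,\lambda)$ are disjoint. The same statements hold in $\wt G$.
\end{lem}

\begin{proof}
By Jordan decomposition and cuspidality, $\wt\lambda$ has zero Lusztig restriction to every maximal torus whose Sylow $\Phi_e$-torus is not central in $\wt\bL$. By our choice of $r$, every class of $\tau F$-stable maximal tori of $\wt\bL^r$ contains a torus $\mathbf{T}^r$, so Lemma \ref{lem:lift} gives the same property for $\wt\lambda^\sharp$. Writing the regular character in terms of Deligne--Lusztig characters, we see that $|\wt L^\sharp:Z(\wt L^\sharp)|_\ell$ divides $\wt\lambda^\sharp(1)$. Hence $\bl(\lambda^\sharp)$ has the central defect group $P$, and $\lambda^\sharp$ is its only character that is trivial on $P$. As $N^\sharp/L^\sharp$ is an $\ell'$-group, $(P,\bl(\lambda^\sharp))$ is a maximal Brauer pair. This gives the defect group and the local statement.

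There are fewer than $\ell$ roots, so some $x\in P$ has centraliser $\bL^r$. The character formula gives $\chi^\sharp(xy)=\sR\chi^\sharp(xy)$ for $\ell$-regular $y\in L^\sharp$. By Lemma \ref{lem:lift}, the generalised decomposition number of $\chi^\sharp$ at $(x,\lambda^\sharp)$ is $\pm\langle R\lambda,\chi\rangle$. If it is non-zero, then $\chi^\sharp\in\beta$ by Brauer's second main theorem. The converse holds because the subsection is major \cite{Bra68} and $\bl(\lambda^\sharp)$ has only one Brauer character.

If two series meet, their maximal Brauer pairs are $G^\sharp$-conjugate, and so $G$-conjugate by Glauberman's lemma. The proof for $\wt G$ is the same.
\end{proof}

Put $\cE=\cE(G,\lambda)$. By disjointness, its stabiliser in $A$ is $A_1=GA_{\bL,\lambda}$, and $A_1$ contains $A_\chi$ for each $\chi\in\cE$. Let $G_1$, $N_1$ and $L_1$ be the intersections of $A_1$ with $\wt G$, $\wt N$ and $\wt L$. By (L1) and the Clifford correspondence, induction gives bijections
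\begin{equation}\label{eq:unions}
\irr(G_1\mid\cE)\to\bigcup_\nu\cE(\wt G,\nu\wt\lambda),\qquad
\irr(N_1\mid\lambda)\to\bigcup_\nu\irr(\wt N\mid\nu\wt\lambda),
\end{equation}
where $\nu$ runs over $\irr(\wt G/G)$. In both unions, two members coincide if their characters $\nu\wt\lambda$ are $\wt N$-conjugate, and are disjoint otherwise. Let $\lambda_1\in\irr(L_1\mid\lambda)$ be the character that induces $\wt\lambda$.

We may assume that $A_1=G_1\rtimes E_1$ with $E_1\leq E$. This is clear if $G=\wt G$. Otherwise choose a constituent $\chi_0$ of the restriction of $\wt\chi_{1_W}$ as in (L3), and replace $\lambda$ by an $\wt L$-conjugate so that $\chi_0\in\cE$. By Proposition \ref{prop:param}, $A_1$ stabilises the $\wt G$-orbit of $\chi_0$. Hence $A_1=G_1A_{\chi_0}=G_1E_{\chi_0}$.

Next we realise multiplication by linear characters as a group action. Put $\Lambda=\irr(G_1/G)$, and let $C$ be the group of $|G_1:G|$-th roots of unity, with natural character $\iota$. Let $\nu\in\Lambda$ act on $G_1\times C$ by $(g,c)\mapsto(g,\nu(g)c)$. Put
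\[K=G_1\times C,\qquad X=K\rtimes(\Lambda\rtimes E_1),\qquad\theta=\lambda_1\times\iota .\]
The group $X$ acts on Levi subgroups through its quotient $A_1$. Let $I=X_{\bL,\theta}$ and $I_0=I\cap K$. Then $I_0/(L_1\times C)\cong W$. Let $\cX\subseteq\irr(K\mid\iota)$ be the set corresponding to $\cE(\wt G,\wt\lambda)$ under \eqref{eq:unions}. Its stabiliser in $X$ is $KI$.

\begin{prop}\label{prop:identity}
For all $x,y\in I$ with $[x,y]\in K$ we have $c_\cX(x,y)=c_{\irr(I_0\mid\theta)}(x,y)$. This holds in case $(*)$ as well.
\end{prop}

\begin{proof}
The stabiliser of $\beta$ in $\wt G^\sharp$ is $G_1^\sharp=G^\sharp Z(\wt G^\sharp)G_1$. Let $\beta_1$ be the Fong--Reynolds correspondent over $\beta$ of $\bl(\wt\lambda^\sharp)^{\wt G^\sharp}$. It has the abelian defect group $Z(\wt L^\sharp)_\ell$, and its Brauer correspondent is the block over $\lambda_1^\sharp$. By Lemma \ref{lem:blocks}, the $\tau$-fixed characters of $\beta_1\times\iota$ and of its Brauer correspondent are the lifts of $\cX$ and of $\irr(N_1\times C\mid\theta)$.

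The field and graph automorphisms act diagonally on $\wt G^\sharp$ and induce the group $E\times\langle\tau\rangle$. Also, $\Lambda$ is the group of $\tau$-fixed characters of $G_1^\sharp/G^\sharp$. So we can form $(G_1^\sharp\times C)\rtimes(\Lambda E_1\times\langle\tau\rangle)$ and apply Proposition \ref{prop:trace} to $\beta_1\times\iota$ and the pair $(x\tau,y)$. Since $\tau$ is a power of $x\tau$, only $\tau$-fixed characters contribute. Lemma \ref{lem:glauberman} gives $c_\cX(x,y)=c_{\irr(N_1\times C\mid\theta)}(x,y)$. Finally, the Clifford correspondence preserves factor sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:series}]
Proposition \ref{prop:param} gives an $I$-equivariant bijection $\eta\mapsto\xi_\eta$ from $\irr(W)$ to $\cX$.

\emph{Step 1: $\theta$ extends to $I_0$.} Proposition \ref{prop:identity} with $x=y=1$ gives $|\irr(I_0\mid\theta)|=|\irr(W)|$. The left side counts the conjugacy classes of $W$ that are regular for the factor set of $\theta$. So all classes are regular, which means that this factor set is symmetric. It is trivial by Lemma \ref{lem:reflection}(i).

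\emph{Step 2: $\theta$ has an $I$-invariant extension.} Take any extension $\wh\theta$. For $x\in I$ write $\wh\theta^x=\wh\theta\delta_x$, where $\delta_x$ is a linear character of $W$. The number of fixed points of $x$ on $\irr(I_0\mid\theta)$ is the trace of the map $f\mapsto f^x\delta_x$ on class functions of $W$. This trace is the sum of the values of $\delta_x$ on the $x$-stable classes. The number of fixed points on $\cX$ is the number of $x$-stable classes. By Proposition \ref{prop:identity}, $\delta_x$ is therefore $1$ on every $x$-stable class.

For a reflecting hyperplane $h$, let $W_h$ be its pointwise stabiliser in $W$, and let $\wh\theta_h$ be the restriction of $\wh\theta$ to the preimage of $W_h$. The determinant is faithful on $W_h$, so the setwise stabiliser $I_h$ centralises $W_h$. By the previous paragraph, $I_h$ fixes $\wh\theta_h$. Keep $\wh\theta_h$ for one $h$ in each $I$-orbit and conjugate it. This gives an $I$-stable family of extensions $\wh\theta_h\kappa_h$, with $\kappa_h\in\irr(W_h)$. The family $(\kappa_h)$ is $W$-stable, so it is the family of restrictions of a unique linear character $\kappa$ of $W$ \cite{Sta77}. By uniqueness, $\wh\theta\kappa$ is $I$-invariant. From now on we call it $\wh\theta$.

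\emph{Step 3: $\xi_\eta$ and $\wh\theta\eta$ define the same class in $H^2(I_\eta/I_0,\CC^\times)$.} By Lemma \ref{lem:reflection}(ii), $c_{\wh\theta\eta}(x,y)=c_{\wh\theta}(x,y)$ whenever $x$ and $y$ fix $\eta$. If they fix exactly $m$ characters of $W$, Proposition \ref{prop:identity} reads
\[\sum_{\eta\text{ fixed}}c_{\xi_\eta}(x,y)=m\,c_{\wh\theta}(x,y).\]
The left side is a sum of $m$ roots of unity, so each of them equals $c_{\wh\theta}(x,y)$. The quotient of the two classes is thus symmetric. The group $I_\eta/I_0$ is the stabiliser of $\xi_\eta$ in $\Lambda\rtimes E_1$, and a character in $\Lambda$ that fixes $\xi_\eta$ is trivial on $Z(\wt G)$. So Lemma \ref{lem:bogomolov} applies.

\emph{Step 4: descent to $G$.} We follow the usual argument for graded Morita equivalences \cite{Mar96}. Let $\zeta_\eta$ be the character of $N_1\times C$ induced from $\wh\theta\eta$, and put
\[\Delta=\{(x,y)\in X\times X_\bL\mid xK=yK\}.\]
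By Step 3, $\xi_\eta\times\overline{\zeta_\eta}$ extends to its stabiliser in $\Delta$. Take one such extension for each $I$-orbit on $\irr(W)$, induce them to $\Delta$, and let $M$ be the direct sum. By \eqref{eq:unions}, the character of $M$ on $G_1\times N_1$ is $\sum\xi\times\overline{\zeta(\xi)}$, for a bijection $\zeta:\irr(G_1\mid\cE)\to\irr(N_1\mid\lambda)$. In particular, $\CC G_1$ maps onto $\operatorname{End}_{N_1}(M)$.

Let $M_1$ be the fixed space of the diagonal copy of $\Lambda$ in $\Delta$. Each of $G_1/G$ and $N_1/N$ permutes the eigenspaces of $\Lambda$ regularly, and $M_1$ is a module for
\[\Delta_1=\{(a,b)\in A_1\times(A_1)_\bL\mid aG=bG\}.\]
Taking $\Lambda$-fixed points, we find that $\CC G$ maps onto $\operatorname{End}_{N_1}(M)^\Lambda=\operatorname{End}_N(M_1)$. So the character of $M_1$ on $G\times N$ is $\sum\chi\times\overline\psi$, for a bijection $\chi\mapsto\psi$ from $\cE$ to $\irr(N\mid\lambda)$.

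The action of $\Delta_1$ shows that this bijection is equivariant. It also extends $\chi\times\overline\psi$ to its stabiliser in $\Delta_1$. This extension has the form $\cP\otimes\overline{\cP'}$, where $\cP$ and $\cP'$ are projective representations with equal factor sets. Since $M$ is induced from $M_1$, the bijection defined by $(\cP,\cP')$ on $G_1$ is $\zeta$. The characters $\xi$ and $\zeta(\xi)$ lie over the same character of $Z(\wt G)$, so $(\cP,\cP')$ is a central isomorphism. This proves (ii).

For (i), let $\wt\chi_\eta$ lie over $\chi$, and let $\wt\psi$ correspond to it, so that $\langle\wt\lambda,\wt\psi_{\wt L}\rangle=\eta(1)$. Let $n$ be the number of $\wt N$-conjugates of $\wt\lambda$ that lie over $\lambda$. By (L1) and (ii), both $\wt\chi_\eta$ and $\wt\psi$ restrict without multiplicities. Computing $\langle(R\lambda)^{\wt G},\wt\chi_\eta\rangle$ and $\langle\lambda^{\wt N},\wt\psi\rangle$ in two ways gives
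\[|G_1:\wt G_\chi|\,\langle R\lambda,\chi\rangle=\pm n\eta(1),\qquad|N_1:\wt N_\psi|\,\langle\lambda,\psi_L\rangle=n\eta(1).\]
The two indices are equal, and (i) follows.
\end{proof}

\section{Quasi-isolated blocks}\label{sec:qi}

Now let $p\nmid q$ be an odd prime, let $e$ be the order of $q$ modulo $p$, and put $p^a=\Phi_e(q)_p$. For an $e$-split Levi subgroup $\bL$, put $Q=Z(L)_p$ and $\wt Q=Z(\wt L)_p$. The lattice $Y(\bS)$ is a module over the ring of $e$-th cyclotomic integers. Its completion at a suitable prime over $p$ is a $\ZZ_p$-lattice $Y$ with $(\bS^F)_p\cong Y/p^aY$. The group $N/L$ acts faithfully on $Y$, and so on $Y/pY$ by Minkowski's lemma. Hence, if $C^\circ_\bG(Q)=\bL$, then $C_G(Q)=L$ and $N_A(Q)=A_\bL$.

The first two lemmas identify the characters of height zero. They hold in $\wt G$ with the same proofs.

\begin{lem}\label{lem:congruence}
If $C^\circ_\bG(Q)=\bL$, then $\sR\chi(y)\equiv\chi(y)\pmod\fp$ for all $\chi\in\irr(G)$ and $y\in L$.
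\end{lem}

\begin{proof}
Let $\bU$ be the unipotent radical of a parabolic subgroup with Levi complement $\bL$. For an $L$-stable closed subgroup $\bV\leq\bU$, the group $G\times L$ acts on $\bX_\bV=\{g\in\bG\mid g^{-1}F(g)\in\bV\}$. Pairing its Lefschetz character with $\chi$ gives a generalised character $f_\bV$ of $L$. We have $f_\bU=\sR\chi$ and $f_1=\chi_L$.

Let $x\in Q$, let $y\in L$ be $p$-regular, and let $g\in G$. A point of $\bX_\bV$ fixed by the semisimple part of $(g,xy)$ lies in $\bX_{C_\bV(x)}$. So $f_\bV(xy)=f_{C_\bV(x)}(xy)$ by \cite[Theorem 3.2]{DL76}. Modulo $\fp$, the value of a generalised character depends only on the $p'$-part of the argument. Hence $f_\bV\equiv f_{C_\bV(x)}$. Repeat this for generators of $Q$, and use $C_\bU(Q)=1$.
\end{proof}

\begin{lem}\label{lem:height}
Suppose that $C^\circ_\bG(Q)=\bL$. Let $b_0$ be a block of $L$, put $b=b_0^N$ and $B=b_0^G$, and let $\chi\in\irr(G)$.
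\begin{enumerate}
\item If the $b_0$-component of $\sR\chi$ is non-zero modulo $\fp$, then $\chi$ lies in $B$.
\item Suppose that $b$ and $B$ have a common defect group $D$. Then $\chi\in\irr_0(B)$ if and only if $\sR\chi(1_by)\not\equiv0$ for some $y\in C_G(D)$. Likewise, $\psi\in\irr(N)$ lies in $\irr_0(b)$ if and only if $\psi(1_by)\not\equiv0$ for some $y\in C_G(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $1_b$ is the sum of the $N$-conjugates of $1_{b_0}$, and that $C_G(D)\leq L$. By Lemma \ref{lem:congruence} we may replace $\sR\chi$ by $\chi$, viewed as a linear form on $kG$. If $z\in kG$ is fixed by a $p$-subgroup $T$, then $\chi(z)=\chi(\br_T(z))$. So $\chi(1_{b_0}y)=\chi(\br_Q(1_{\bl(\chi)})1_{b_0}y)$ for $y\in L$, which gives (i).

A character $\chi$ of $B$ has height zero exactly when it is non-zero modulo $\fp$ somewhere on $C_G(D)$. One direction follows from the integrality of $|y^G|\chi(y)/\chi(1)$, and the other by taking $y$ in a defect class. If $\chi(1_by)=\chi(\br_D(1_b)y)$ is non-zero, this and (i) give $\chi\in\irr_0(B)$. Conversely, let $\chi\in\irr_0(B)$. Then $\chi$ is non-zero on $kC_G(D)\br_D(1_B)$. The block idempotents in $\br_D(1_B)$ are conjugate under $N_G(D)$, so $\chi$ is non-zero on each of their blocks. If $f$ is one that occurs in $\br_D(1_b)$, then $\chi(1_bfy)=\chi(fy)\neq0$ for some $y\in C_G(D)$. The same argument applies to $N$.
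\end{proof}

For the rest of this section, $B$ is a block of $G$ in $\cE_p(G,s)$, where the $p'$-element $s$ is \emph{strictly quasi-isolated}. This means that $C^\circ_{\bG^*}(s)C_{G^*}(s)$ lies in no proper Levi subgroup. Outside type $A$, the order of $s$ is at most $6$ \cite{Bon05}. If $\wt G=\GL_n(\epsilon q)$, then the order $m$ of $s$ divides $q-\epsilon$, and a lift of $s$ has centraliser
\begin{equation}\label{eq:typeA}
\GL_{n/m}((\epsilon q)^j)^{m/j}
\end{equation}
for some divisor $j$ of $m$ \cite[Section 5]{Ruh22b}.

\begin{prop}\label{prop:structure}
There are an $e$-split Levi subgroup $\bL$ and a cuspidal character $\wt\lambda_0\in\cE(\wt L,\wt s)$, where $\wt s$ is a $p'$-element lifting $s$, with the following properties.
\begin{enumerate}
\item The block $\wt b_0=\bl(\wt\lambda_0)$ has defect group $\wt Q$. Its characters are the products of $\wt\lambda_0$ with the linear characters $\wh t$, for $t\in Z(\wt L^*)_p$, and they are all cuspidal.
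\item $C_\bG^\circ(Q)=\bL$.
\item $B=b_0^G$ for some block $b_0$ of $L$ covered by $\wt b_0$.
\end{enumerate}
If a character of $\wt b_0$ is as in $(*)$, then it is $\wt\lambda_0$, and $W=\wt N_{\wt\lambda_0}/\wt L$ is a $p'$-group.
\end{prop}

\begin{proof}
By \cite[Theorem A]{KM15}, $B$ contains $\cE(G,\lambda_0)$ for some cuspidal $\lambda_0\in\cE(L,s)$ whose unipotent correspondent $\lambda_s$ has central defect on $[\bL_s,\bL_s]^F$, where $\bL_s=C^\circ_{\bL^*}(s)$. In fact this defect is zero. Only factors of types $A$ and $E_6$ can have a rational centre of order divisible by $p$. In that case the former have no $e$-cuspidal unipotent characters, and those of the latter have defect $5$ at the prime $3$. Choose $\wt\lambda_0\in\cE(\wt L,\wt s)$ over $\lambda_0$.

(i) To see that $\wt\lambda_0$ has central defect, we must show that $|Z^\circ(\bL_s)^F|_p=|Z^\circ(\bL^*)^F|_p$. If $G={}^3D_4(q)$ and $p=3$, then $s=1$ or $\bL$ is a torus, and this is clear. In all other cases the order $\delta_0$ of the graph automorphism induced by $F$ is prime to $p$. Put $\bC=C^\circ_{\bG^*}(s)$, and let $F$ act as $q\phi$ on a maximally split torus of $\bC$. Since $s^{q^4}=s$, the Weyl group element $\phi^{4\delta_0}$ fixes $s$. It also stabilises a base of the roots of $\bC$, so it belongs to a copy of the $p'$-group $C_{\bG^*}(s)/\bC$. Thus the order $\delta$ of $\phi$ is prime to $p$.

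Let $F$ act as $q\phi'$ on a maximal torus of $\bL_s$. Then $(\phi')^{e\delta}$ lies in the Weyl group of $\bC$ and centralises the Sylow $\Phi_e$-torus of $Z^\circ(\bL_s)$. So it lies in the Weyl group of $\bL_s$. Hence $\phi'$ has $p'$-order on $Z^\circ(\bL_s)$, and no $\Phi_{ep^i}$ with $i>0$ divides the polynomial order of this torus. The two centres have the same Sylow $\Phi_e$-torus, so the equality follows. Now $\wt b_0$ has $|\wt Q|=|Z(\wt L^*)|_p$ characters, and the characters $\wh t\,\wt\lambda_0$ lie in distinct Lusztig series. This proves (i).

In case $(*)$ we have $p\geq5$, while $\wt st$ has order $2$ or $3$, so $t=1$. If $p$ divides the order of the Weyl group of $\bC$, then $e\in\{3,4,6\}$, and $W$ is a $\{2,3\}$-group by \cite[Table 1]{BMM93}. This proves the last assertion.

(ii) If $p$ is good, $p\nmid|Z(G)|$, and $(G,p)\neq({}^3D_4(q),3)$, this is \cite[Proposition 13.19]{CE04}. In type $A$ with $p\mid q-\epsilon$, we have $\wt L=\GL_j(\epsilon q)^{n/j}$ by \eqref{eq:typeA}. The elements $(z,z^{-1},1,\dots,1)$ of $Q$ and their permutations separate the factors.

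There remain the exceptional groups at bad primes, including ${}^3D_4(q)$ at $3$. For $s\neq1$ in types $F_4$ and $E_n$, the equality is verified for each cuspidal pair in \cite[Sections 3--6]{KM13}, with the additions in \cite{KM23}. Otherwise $s=1$ or $\bL$ is a torus, so $L$ has an $e$-cuspidal unipotent character. Suppose that a root outside $\bL$ is trivial on $Q$. It is a root of an $e$-split Levi subgroup $\bM$ that is minimal over $\bL$. By \cite[Proposition 3.3]{CE94}, $p$ is bad for $\bM$. By \cite[Table 1]{BMM93} and the first paragraph of this proof, $\bL<\bM$ then has type $A_5<E_6$ or $E_7<E_8$. In both cases $\bS$ contains the image of a coroot on which the roots of $\bM$ outside $\bL$ take the values $\pm1$ and $\pm2$. This is a contradiction, as $p$ is odd.

(iii) Some constituent of $R\wt\lambda_0$ has multiplicity prime to $p$. Outside $(*)$ we take $\wt\chi_{1_W}$, and in case $(*)$ we use $\langle R\wt\lambda_0,R\wt\lambda_0\rangle=|W|$. By Lemma \ref{lem:height}(i), this constituent lies in $\wt b_0^{\wt G}$. So this block covers $B$, and $B=b_0^G$ for a suitable $\wt L$-conjugate $b_0$ of $\bl(\lambda_0)$.
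\end{proof}

Keep this notation, and put $b=b_0^N$ and $\wt B=\wt b_0^{\wt G}$. Let $D$ be a defect group of $b$ that stabilises $b_0$. Then $D\cap L=Q$.

\begin{prop}\label{prop:bijection}
Suppose that $D$ is a defect group of $B$. Then there is an $A_{\bL,b}$-equivariant bijection $\irr_0(B)\to\irr_0(b)$, $\chi\mapsto\psi$, with $(A_\chi,G,\chi)\sim_G(A_{\bL,\psi},N,\psi)$.
\end{prop}

\begin{proof}
Assume first that $(*)$ does not occur. Apply Theorem \ref{thm:series} to orbit representatives in $\irr(b_0)$. This gives an equivariant bijection from the union of the series $\cE(G,\lambda)$, $\lambda\in\irr(b_0)$, onto $\irr(b)$. It satisfies $\sR\chi(1_by)=\pm\psi(y)$ for $y\in L$, while $\sR\chi(1_by)=0$ for $\chi$ outside the union. By Lemma \ref{lem:height}(ii), it restricts to a bijection $\irr_0(B)\to\irr_0(b)$.

In case $(*)$ the same applies to all $\lambda\neq\lambda_0$. Here $Z(G)=1$ and $A/G$ is cyclic. So Proposition \ref{prop:identity} with $y=1$ gives an equivariant bijection $\cE(G,\lambda_0)\to\irr(N\mid\lambda_0)$, and corresponding triples are centrally isomorphic. These two sets lie in $B$ and $b$. They consist of characters of height zero by \cite[Theorem 1.1]{KM13}, because $D=Q$ is abelian.

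Let $J$ and $\mu$ be given by Lemma \ref{lem:mu} for $\chi$ and $\psi$. By part (iii) of that lemma, it suffices to show that $\mu$ is trivial on $J\cap\wt G$. This is clear if $\wt G/GZ(\wt G)$ is a $p$-group. Otherwise extend $\mu$ from $J\cap\wt G$ to a character $\nu$ of $\wt G/G$ of $p'$-order. Choose $\wt\chi\in\cE(\wt G,\wh t\,\wt\lambda_0)$ over $\chi$. By Theorem \ref{thm:series}(ii) and Lemma \ref{lem:mu}(ii), $\nu\wt\chi$ lies in $\wt B$. We claim that $\nu$ fixes some character of $\wt B$.

If $p\nmid|\wt G:GZ(\wt G)|$, then $\nu\wt\chi$ has height zero. By Lemma \ref{lem:height}(ii) in $\wt G$, it lies in the series of a character of $\wt b_0$. By disjointness, $\nu\wt b_0$ is $\wt N$-conjugate to $\wt b_0$, so their canonical characters $\nu\wt\lambda_0$ and $\wt\lambda_0$ are conjugate. By Proposition \ref{prop:param}, $\nu$ fixes the character $\wt\chi_{1_W}$ of $\cE(\wt G,\wt\lambda_0)$, which lies in $\wt B$. In the remaining case the type is $A$ and $p\mid q-\epsilon$. Then $\irr(\wt B)=\cE_p(\wt G,\wt s)$ by \cite{FS82}, and this set contains both $\wt\chi$ and $\nu\wt\chi$. So $\nu$ stabilises $\cE(\wt G,\wt s)$ and fixes its semisimple character. This proves the claim.

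The fixed character lies over some $\chi'\in\irr(B)$. By (L1) and Gallagher's theorem, $\nu$ is trivial on $\wt G_{\chi'}$. This group contains $J\cap\wt G$ by Lemma \ref{lem:mu}(i).
\end{proof}

For good primes $p\geq5$ the next lemma is a well-known property of the Cabanes subgroup. The main point is the prime $3$.

\begin{lem}\label{lem:characteristic}
The subgroup $Q$ is characteristic in $D$, unless $p=3$ and one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $B$ is the principal block of $G_2(q)$ or ${}^3D_4(q)$.
\item $D$ is extraspecial of order $27$ and exponent $3$, with centre $Z(G)_3$, and $N/L\cong W\cong\fS_3$. Moreover, either $\wt L=\GL_j(\epsilon q)^3$ with $3\nmid j$, or $\bL<\bG$ has type $D_4<E_6$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q'\neq Q$ be the image of $Q$ under an automorphism of $D$. Both are abelian and normal in $D$. So $U=Q'Q/Q$ acts quadratically on $Q$, and $|U|\geq|Q:C_Q(U)|$. Since $U$ is faithful on $Y/pY$, it is elementary abelian. For $1\neq w\in U$, the $\ZZ_p\langle w\rangle$-lattice $Y$ is a direct sum of trivial lattices, free lattices and copies of $\ZZ_p[\zeta_p]$. As $(w-1)^2$ vanishes on $Y/p^aY$, we must have $p=3$ and $a=1$, and there is no free summand.

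The commuting idempotents $(1+w+w^2)/3$ therefore preserve $Y$. So $Y$ is the direct sum of $Y^U$ and of $i$ copies of $\ZZ_3[\zeta_3]$, for some $i$, on each of which $U$ acts by a non-trivial character. Then $U$ embeds in $C_3^i$, while $|U|\geq3^i$. Hence some $w\in U$ satisfies
\begin{equation}\label{eq:lattice}
Y\cong Y^w\oplus\ZZ_3[\zeta_3].
\end{equation}
This element lies in no subgroup $\mathfrak{A}_4$ of $N/L$, because the commutator of $Y$ with the four-group would be a free summand. For the same reason, $N/L$ does not act on $Y$ by signed permutations. This rules out the classical groups, except for type $A$ with $3\mid q-\epsilon$. There $N/L=\fS_{n/j}$, and $w$ is a $3$-cycle, so $n=3j$.

Let $G$ be exceptional. The element $w$ fixes the canonical character of $b_0$, so it multiplies $\wt\lambda_0$ by a character of $\wt G/G$ of $3'$-order. Having order $3$, it lies in $W$, which is a Weyl group since $e\leq2$. By \eqref{eq:lattice}, $w$ lies in a parabolic subgroup of type $A_2$ or $G_2$. This subgroup is an irreducible factor of $W$, for otherwise $w$ would lie in a subgroup $\mathfrak{A}_4$ of a parabolic subgroup of rank $3$. By \cite{Bon05}, the centraliser of a quasi-isolated $3'$-element has no factor $A_2$. By \cite[Table 1]{BMM93}, and as $\lambda_s$ has defect zero on the derived subgroup, either (a) holds or $\bL_s$ has type $D_4$ inside a factor $E_6$ of $C^\circ_{\bG^*}(s)$. In the latter case $\bL$ has type $D_4$, and $\bG$ has type $E_6$ or $E_7$. In type $E_7$ we have $N/L=W(B_3)$, where every element of order $3$ lies in an $\mathfrak{A}_4$.

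We are left with the two Levi subgroups in (b). There $Q\cong C_3^2$, and $D=QQ'$ has the stated structure.
\end{proof}

\begin{theo}\label{thm:qi}
Suppose that Conjecture \ref{conj:iAM} holds for all proper subgroups of $G$, and that $B$ is not the principal $3$-block of $G_2(q)$. Then it holds for $B$.
\end{theo}

\begin{proof}
If $\bL=\bG$, then $B$ has central defect. So we may assume that $N<G$, and Conjecture \ref{conj:iAM} holds for $b$ and $N\unlhd A_\bL$. Its $N$-block isomorphisms are $G$-block isomorphisms, since $C_A(D)\leq A_\bL$ \cite[Lemma 2.11]{Ros22}.

If $Q$ is characteristic in $D$, then $N_A(D)\leq A_\bL$. For the principal $3$-block of ${}^3D_4(q)$, the same inclusion follows from \cite[Theorem 5.14]{Mal07} and a Frattini argument. In these cases $D$ is a defect group of $B$, and we compose the bijection of Proposition \ref{prop:bijection} with the one for $b$.

Now assume that case (b) of Lemma \ref{lem:characteristic} holds, and let $w$ generate $D/Q$. The group $Z(\bL)/\bS$ has order prime to $3$. So $Y$ has index $3$ in the corresponding lattice $Y_{\rm ad}$ of the adjoint group. Hence $Y=(w-1)Y_{\rm ad}$ and $[\wt Q,w]=Q$. A defect group $\wt D$ of $\wt b_0^{\wt N}$ thus has derived subgroup of order $9$, and $\wt Q$ is its only abelian maximal subgroup. It follows that $\wt D$ is a defect group of $\wt B$, and so $D$ is one of $B$. Proposition \ref{prop:bijection} applies, and it remains to compare the Brauer correspondents in $N_N(D)$ and $N_G(D)$.

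Let $(D,f)$ be a Brauer pair containing $(Q,b_0)$. Put $H=N_A(D,f)$, $H_0=H\cap G$, $H'=N_H(Q)$ and $H_0'=H'\cap G$. By the Fong--Reynolds theorem, the characters to be compared are induced from the characters of $H_0$ and $H_0'$ over $f$. The image of $H_0$ in $\out(D)=\GL_2(3)$ is a $3'$-subgroup of $\operatorname{SL}_2(3)$. It is normalised by $\wt Q$, which induces a transvection with axis $Q/Z(D)$. Moreover $H_0\wt Q\unlhd H$, because $G\wt Q/G$ is the Sylow $3$-subgroup of $\wt G/G$. So either the image of $H_0$ is central and $H=H'$, or it is $Q_8$ and $H=H_0H'$. In the first case we match each character of $H_0$ with itself.

In the second case, the canonical character of $f$ has four extensions to $H_0/D$, as $Q_8$ has trivial Schur multiplier. Exactly one of them, say $\varphi$, is fixed by $\wt Q$, so $\varphi$ is $H$-invariant. The characters of height zero over $f$ are the products of $\varphi$, or of its restriction, with the irreducible characters of
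\[H_0/C_G(D)\cong C_3^2\rtimes Q_8\qquad\text{and}\qquad H_0'/C_G(D)\cong C_3^2\rtimes C_2 .\]
These groups are normal in $\aut(D)$ and in $\aut(D)_Q$, respectively, with the same quotient $\fS_3$. Each has six irreducible characters, of which three are invariant and three form one orbit. All of them extend to their stabilisers, since $\fS_3$ has cyclic Sylow subgroups. Match them equivariantly, and tensor their extensions with a single projective representation of $H$ associated with $\varphi$.

In both cases we obtain projective representations with equal factor sets, whose restrictions to $C_H(D)$ are multiples of the same one. After induction, the value of $\omega$ on a class sum $z$ depends only on the part of $z$ supported on $C_H(D)$. The induced triples are therefore $G$-block isomorphic. The bijection is equivariant under $H'$, and $N_A(D)_B=N_G(D)H'$. Composing the three bijections completes the proof.
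\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

We use Ruhstorfer's reduction in the following form.

\begin{theo}[Ruhstorfer]\label{thm:Ruh}
Let $G=\bG^F$ be as above, with $p\nmid q$. Suppose that all non-abelian simple groups smaller than $G/Z(G)$ are AM-good. Then Conjecture \ref{conj:iAM} holds for every block of $G$ that is not strictly quasi-isolated.
\end{theo}

This is what the proof of \cite[Theorem C]{Ruh22a} gives, although the wording there differs in two ways. Its hypothesis concerns the quasi-isolated blocks of all groups of Lie type, but it is applied only to the simple components of the Levi subgroup dual to the smallest one containing $C^\circ_{\bG^*}(s)C_{G^*}(s)$. It also assumes that the Schur multiplier is not exceptional, which serves to identify $\bG^F$ with the universal covering group. We treat the exceptional covers with the next two lemmas.

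\begin{lem}\label{lem:McKay}
Let $S$ be a non-abelian simple group with a Sylow $p$-subgroup $P$ such that $C_S(P)=Z(P)$. Suppose that $C_{\aut(S)}(P)=Z(P)$, or that $\out(S)$ embeds in the product of $\fS_3$ and a cyclic group. Then Conjecture \ref{conj:iAM} holds for the blocks with Sylow defect groups of every covering group $G$ of $S$.
\end{lem}

\begin{proof}
These blocks and their Brauer correspondents are determined by the character of $Z(G)_{p'}$ that they cover. The inductive McKay condition (\cite{CS26}, \cite{Ros23}) gives an equivariant bijection with central isomorphisms, which therefore respects Brauer correspondence. Apply Lemma \ref{lem:mu} with a Sylow subgroup as $Q$. Under the first assumption $J/GC_A(G)$ is a $p$-group, so $\mu=1$. Under the second, use part (iii) with $A_0=GC_A(G)$.
\end{proof}

\begin{lem}\label{lem:covers}
Let $p$ be odd, and let $G$ be a covering group of one of the groups
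\[L_3(4),\quad G_2(4),\quad S_6(2),\quad O_8^+(2),\quad U_6(2),\quad F_4(2),\quad{}^2E_6(2).\]
Then Conjecture \ref{conj:iAM} holds for every block $B$ of $G$ over a non-trivial character of $Z(G)_2$.
\end{lem}

\begin{proof}
We use \cite{Atlas}. Put $S=G/Z(G)$ and $Z=Z(G)_p$, and let $D$ be a defect group of $B$. Blocks with cyclic defect groups are covered by \cite{KS16}. If $p\geq5$, we may therefore assume that $|D|=p^2$ and $S\neq L_3(4)$.

Let $p=3$. Lemma \ref{lem:McKay} applies to $S$, so we may assume that $D$ is neither central nor a Sylow subgroup. Then $C_S(D/Z)$ is not a $3$-group, which excludes $L_3(4)$. We claim that $|D/Z|\leq9$. This is clear for $G_2(4)$. In the other groups, the centraliser of an element of order $3$ is either a $\{2,3\}$-group without non-trivial normal $2$-subgroups, or a group $C_3\times T$. Here $T=\fS_6$ in $S_6(2)$; $T=U_4(2)$ in $O_8^+(2)$ and $U_6(2)$; $T=S_6(2)$ in $F_4(2)$; and $T=U_6(2)$ or $O_8^+(2).3$ in ${}^2E_6(2)$. Take this element in the centre of $D/Z$. Then $D/Z=C_3\times D_1$, where $D_1$ is a non-Sylow defect group of a central extension of $T$ by a $2$-group. For $T=\fS_6$ and $T=U_4(2)$ we have $D_1=1$. Hence $|D_1|\leq3$ for the other groups $T$; in the last case this uses that triality permutes the three relevant classes of $O_8^+(2)$. The claim follows.

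Now $D/Z$ is abelian and $|\out(G)_B|\leq2$ for all $p$. Proposition \ref{prop:trace}, applied to $G/Z$ with $\ell=p$, gives an equivariant bijection between the characters that are trivial on $Z$. They have height zero by \cite[Theorem 1.1]{KM13}. Other characters of height zero occur, on either side, only if $|Z|=3$ and $D$ is abelian. Their numbers then agree by Proposition \ref{prop:trace} for $G$. By Galois conjugation they are divided equally between the two faithful characters of $Z$, which any outer involution interchanges. We obtain an equivariant bijection that preserves central characters. Since $\out(G)_B$ is cyclic, it gives central isomorphisms, and Lemma \ref{lem:mu}(iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By \cite{Ruh25} we may assume that $p$ is odd. By \cite[Theorem 7.1]{NS14} it suffices to show that each non-abelian simple group $S$ is AM-good. We use induction on $|S|$ and the classification of finite simple groups.

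The claim is known for alternating groups \cite[Section 8]{Spa13}, for sporadic groups and the Tits group \cite{Bre}, and for Suzuki and Ree groups \cite{Mal14}. If $S$ is of Lie type in characteristic $p$, then every block of a covering group has central or Sylow defect groups, and $C_{\aut(S)}(P)=Z(P)$ \cite[Section 3.1]{GLS}. So Lemma \ref{lem:McKay} applies.

Let $S=G/Z(G)$, with $G=\bG^F$ and $p\nmid q$. By induction, Conjecture \ref{conj:iAM} holds for all proper subgroups of $G$. The principal $3$-block of $G_2(q)$ is covered by Lemma \ref{lem:McKay}, since $\out(S)$ is cyclic and the Sylow $3$-subgroups are self-centralising. With Theorems \ref{thm:qi} and \ref{thm:Ruh}, this proves Conjecture \ref{conj:iAM} for $G$.

Next let $Z\leq Z(G)$. The bijections for $G$ restrict to the characters of $G/Z$, and the central isomorphisms pass to $A_Z/Z$. They remain block isomorphisms on $\wt G/Z$, because $Z$ is central in $\wt G$ \cite[Corollary 4.5]{NS14}. By Lemma \ref{lem:mu}(ii) and (iii), the conjecture holds for $G/Z$.

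It remains to consider exceptional covering groups. We regard $L_3(2)$ as $L_2(7)$ and $U_4(2)$ as $S_4(3)$. The groups $U_4(3)$, $O_7(3)$ and $G_2(3)$ have cyclic Sylow $p$-subgroups for $p\geq5$, so \cite{KS16} applies. The groups still left are those of Lemma \ref{lem:covers}. For them, a block that is trivial on the $2$-part of the centre is a block of a quotient of $\bG^F$, and the lemma covers all other blocks.
\end{proof}

\section{Proof of Theorem \ref{thm:A} and Corollary \ref{cor:B}}\label{sec:AB}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \cite[Theorem C]{Ros-max}, Conjecture \ref{conj:CTC} holds for a block $B$ of $G$ and $d=d(B)$, provided that every non-abelian simple group involved in $G$ is AM-good at $p$. This is the case by Theorem \ref{thm:C}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Let $B$ have abelian defect groups, let $(\sigma,\vartheta)\in\cC^d(B,Z)_\pm$, and let $T$ be the last term of $\sigma$. Then $\bl(\vartheta)$ covers a block $c$ of $C_G(T)$ such that $(T,c)$ is a $B$-Brauer pair. Choose a maximal Brauer pair $(D,f)$ containing it. Since $D$ is abelian, it lies in $C_G(T)$ and is a defect group of $c$. So $\bl(\vartheta)$ has abelian defect groups of order $|D|$, and $d=d(B)$ by \cite[Theorem 1.1]{KM13}. The sets $\cC^d(B,Z)_\pm$ are therefore empty for $d\neq d(B)$, and Theorem \ref{thm:A} covers the remaining defect.
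\end{proof}

\end{document}
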